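\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathfrak F}
\newcommand{\KK}{\mathsf K}
\newcommand{\dd}{\mathsf d}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}

\title{Singular stochastic heat equations with reflection and monotone reaction terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper gives a pathwise solution theory for singular stochastic heat equations with multiplicative noise on the torus, when the reaction term is a maximal monotone graph. Reflection on one or two walls is included, as are singular and discontinuous drifts. We prove that the renormalized approximations converge, with the counterterms of the equation without reaction, and that the limit is continuous in the model and locally Lipschitz in the initial condition. In particular, we construct the reflected generalized parabolic Anderson model in dimensions two and three, and we extend the Wong--Zakai theorem of Hairer and Pardoux to the reflected equation driven by space-time white noise. The main tool is a version, for singular equations, of the Lipschitz solution map used by Cerrai, Guatteri and Tessitore \cite{CGT}.
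\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Stochastic partial differential equations with reflection describe random interfaces constrained by a wall (see \cite{FO}). The basic example is
\begin{equation}\label{refl}
\partial_t u=\Delta u+b(u)+\sigma(u)\,\xi+\eta,\qquad u\geq 0,\qquad \eta\geq 0,\qquad \int u\,d\eta=0,
\end{equation}
where $\xi$ is a noise and the measure $\eta$ is part of the unknown. For space-time white noise in one dimension, Nualart and Pardoux \cite{NP} solved \eqref{refl} with constant $\sigma$. For Lipschitz $\sigma$, existence is due to Donati-Martin and Pardoux \cite{DP} and uniqueness to Xu and Zhang \cite{XZ}. Later developments, such as \cite{DMZ} and the recent papers \cite{LLZ,SZZ}, also use either additive noise or It\^o's integral.

Without the wall much more is known. Regularity structures \cite{Hai} and paracontrolled distributions \cite{GIP} give a pathwise meaning to $\sigma(u)\xi$ for noises, such as spatial white noise, for which there is no It\^o integral. One replaces $\xi$ by a smooth function $\xi_\e$, subtracts diverging counterterms and passes to the limit. For space-time white noise, Hairer and Pardoux \cite{HP} showed that this procedure returns the It\^o solution.

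To our knowledge, whether this theory can accommodate a wall has remained open. For ordinary differential equations driven by rough paths the question is well understood. Existence was proved by Aida \cite{Aida}, uniqueness on the half-line by Deya, Gubinelli, Hofmanov\'a and Tindel \cite{DGHT}, and convergence of the penalization by Richard, Tanr\'e and Torres \cite{RTT}, while Gassiat \cite{Gas} showed that uniqueness may fail for systems. There the reflection term has bounded variation and can be paired with the noise by Young integration. In \eqref{refl} the heat potential of $\eta$ has to compensate the oscillations produced by the noise near the contact set. Hence $u$ cannot be expected to have the uniform local expansion through which $\sigma(u)\xi$ is defined.

\smallskip

In the present work we solve this problem on the torus, for the more general equation
\begin{equation}\label{main-eq}
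\partial_t u\in\Delta u+b(u)+\sigma(u)\,\xi-\beta(u),
\end{equation}
where $\beta$ is a maximal monotone graph. We show that the renormalized approximations of \eqref{main-eq} converge and that $\beta$ requires no new counterterm (Theorems \ref{thm-det} and \ref{thm-stoch}). For \eqref{refl} we characterize the limit as the unique solution of an intrinsic Skorokhod problem (Theorem \ref{thm-skor}). For space-time white noise we identify it with the It\^o solution (Theorem \ref{thm-wz}).

Our starting point is the method of Cerrai, Guatteri and Tessitore \cite{CGT}. They study a reaction-diffusion equation whose diffusion coefficient is non-local in time, so that the reaction term cannot be localized. They remove it from the problem by means of an observation of Salins \cite{Sal}: if $f$ is non-increasing and $P_t$ is the heat semigroup, then the solution of
\begin{equation}\label{salins}
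u_t=\int_0^tP_{t-s}f(u_s)\,ds+z_t
\end{equation}
is a Lipschitz function of $z$ in the sup-norm, with a constant that does not depend on $f$. All the remaining estimates concern the noise term alone. For the obstacle problem this bound goes back to \cite{NP}, and its linearized form is \cite[Lemma 3.6]{DMZ}.

For a singular equation the splitting \eqref{salins} is not available, because $z$ would contain $\sigma(u)\xi$. We therefore put the noise into the semigroup. That is, we replace $P_t$ by the nonlinear flow $\Phi_{s,t}$ of the renormalized equation without reaction, and we prove that the Lipschitz bound persists, uniformly in $\e$ and in the steepness of $f$. This reduces to showing that the equation without reaction, linearized along the solution $u$ of the equation \emph{with} reaction, has a solution $\psi$ bounded from above and away from zero. Alekseev's variation of constants formula \cite{Ale} gives
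\[
\psi_t=D\Phi_{s,t}(u_s)\psi_s+\int_s^tD^2\Phi_{\theta,t}(u_\theta)[f(u_\theta),\psi_\theta]\,d\theta .
\]
On the right-hand side $u$ appears only as an initial condition for $\Phi$, so no expansion of $u$ is needed. The term $f(u)$ is not bounded uniformly, but an argument in the spirit of Kato's inequality controls its mass on parabolic cylinders. To use this information we need kernel estimates for $D\Phi$ and $D^2\Phi$. For linear singular equations, Dirac initial conditions were treated in \cite{HL} by modifying the spaces of modelled distributions. Here we show that the kernel estimates follow from the usual sup-norm bounds and the maximum principle. Thus the proof does not depend on the number of terms in the renormalization. It does use in an essential way that the equation is scalar.

\section{Assumptions}

We fix $T>0$ and $d\geq1$, and write $\T=\R^d/\mathbb Z^d$. We denote by $E$ the space $C(\T)$ with the sup-norm $\|\cdot\|$, and by $B_M$ its closed ball of radius $M$. The symbol $\|\cdot\|$ is also used for operator norms and for the sup-norm in space-time. The open ball in $\T$ with center $x$ and radius $r$ is $B(x,r)$. We set $P_t=e^{t\Delta}$ and $u_t=u(t,\cdot)$.

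\subsection{The coefficients}

\begin{Hypothesis}\label{H1}
The graph $\beta\subset\R\times\R$ is maximal monotone, and its domain $D(\beta)$ has non-empty interior.
\end{Hypothesis}

We denote by $E_\beta$ the set of $\ph\in E$ with values in $\overline{D(\beta)}$, and by $\beta^0(y)$ the element of $\beta(y)$ of least modulus. For $\la>0$ we set
\[
J_\la=(I+\la\beta)^{-1},\qquad f_\la=(J_\la-I)/\la .
\]
We recall from \cite{Bre} that $f_\la$ is non-increasing and $1/\la$-Lipschitz, that $-f_\la(y)\in\beta(J_\la y)$, and that $|f_\la|\leq|\beta^0|$ on $D(\beta)$. Moreover, for every $R$,
\[
\omega_R(\la):=\sup\big\{|y-J_\la y|\,:\,y\in\overline{D(\beta)},\ |y|\leq R\big\}\to0,\qquad\text{as }\la\to0 .
\]
If $\beta^0$ is bounded on bounded subsets of $D(\beta)$, then $\omega_R(\la)=O(\la)$.

\begin{Remark}
Equation \eqref{refl} corresponds to the subdifferential of the convex indicator function of $[0,\infty)$. In that case $f_\la(y)=y^-/\la$ and $\omega_R=0$. Hypothesis \ref{H1} also covers two walls, every non-increasing reaction term on $\R$, the drift $y^{-p}$ on $(0,\infty)$ with $p>0$, and the logarithmic potential on $(-1,1)$.
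\end{Remark}

\begin{Hypothesis}\label{H2}
The functions $b,\sigma:\R\to\R$ are smooth and compactly supported.
\end{Hypothesis}

The condition on the supports only prevents explosion; see Remark \ref{rem-loc}.

\subsection{The noise}

We assume that the equation without reaction can be renormalized. Let $\zeta\in(-2,0)$, and consider the regularity structure associated with this equation, in which the noise is represented by a symbol $\Xi$ of degree $\zeta$ (see \cite[Section 8]{Hai} and \cite{HP}). The equation started from $\ph$ at time $s$ is the fixed point problem
\begin{equation}\label{fix}
U=P_{\cdot-s}\ph+\mathcal P\big(\mathbf 1_{t>s}\,(\hat b(U)+\hat\sigma(U)\,\Xi)\big),
\end{equation}
where $\mathcal P$ is the abstract convolution with the heat kernel.

\begin{Hypothesis}\label{H3}
There are random smooth admissible periodic models $\ZZ_\e$, converging in probability to a model $\ZZ$, such that for $\ZZ_\e$ the reconstruction of the solution of \eqref{fix} satisfies
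\begin{equation}\label{free}
\partial_tu=\Delta u+b(u)+\sigma(u)\,\xi_\e-c_\e(u)-\tilde c_\e(u)\cdot\nabla u,\qquad t>s .
\end{equation}
Here $\xi_\e$ is smooth, and $c_\e$ and $\tilde c_\e$ are polynomials without constant term in $\sigma$ and its derivatives.
\end{Hypothesis}

\begin{Remark}\label{rem-ex}
Hypothesis \ref{H3} is known in the following cases, where $\xi_\e$ is a mollification of $\xi$.
\begin{enumerate}
\item[1.] Space-time white noise with $d=1$, and a smooth compactly supported mollifier which is even in space and rescaled parabolically \cite{HP}. Then $\tilde c_\e=0$ and
\[
c_\e=\e^{-1}c^{(0)}\sigma'\sigma+c^{(1)}(\sigma')^3\sigma+c^{(2)}\sigma''\sigma'\sigma^2,
\]
with constants depending on the mollifier. By \cite[Theorem 1.1]{HP}, if $b$ and $\sigma$ are smooth with bounded first derivatives and $\ph\in E$, the solution of \eqref{free} converges in probability, uniformly on $[0,T]\times\T$, to the It\^o solution of $\partial_tu=\Delta u+b(u)+\sigma(u)\xi$.
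\item[2.] Spatial white noise with $d=2$. Then $\tilde c_\e=0$ and $c_\e=C_\e\sigma'\sigma$, with $C_\e$ of order $|\log\e|$ \cite{Hai}.
\item[3.] The noises covered by the BPHZ theorem \cite{BHZ,CH,BCCH}, among them spatial white noise with $d=3$.
\end{enumerate}
\end{Remark}

\section{Smooth and rough flows}

Let $R\geq1$. Let $a$ and $\tilde a$ be smooth on $[0,T]\times\T\times\R$ and vanish when the last variable has modulus at least $R$. For a Lipschitz function $f$ and $\ph\in E$ we consider
\begin{equation}\label{smooth}
\partial_tu=\Delta u+a(t,x,u)+\tilde a(t,x,u)\cdot\nabla u+f(u),\qquad u_s=\ph .
\end{equation}
We use freely the following classical facts (see \cite{LSU}). There is a unique solution $u_t=\Psi^f_{s,t}\ph$, and the comparison principle holds. The solution is continuous in $(s,t,\ph)$ and under uniform convergence of $f$. If $f$ and $\ph$ are smooth, it is smooth up to $t=s$ and depends smoothly on parameters. We call $\Phi=\Psi^0$ a \emph{smooth flow}. Each $\Phi_{s,t}$ is a smooth map of $E$, with derivatives bounded on bounded sets, and it preserves $B_M$ for $M\geq R$.

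\begin{Definition}
Let $\alpha\in(0,1)$ and $K:(0,\infty)\to[1,\infty)$. A smooth flow belongs to $\CC=\CC(\alpha,R,K)$ if, for all $M>0$, $\ph\in B_M$ and $0\leq t-s\leq1/K(M)$,
\begin{equation}\label{H}
\big\|D^j(\Phi_{s,t}-P_{t-s})(\ph)\big\|\leq K(M)\,(t-s)^\alpha,\qquad j=0,1,2,3 .
\end{equation}
A \emph{rough flow} is a limit of flows in one class $\CC$, uniformly in $0\leq s\leq t\leq T$ and on bounded subsets of $E$. The set of these limits is denoted by $\overline\CC$.
\end{Definition}

No bound on $a$ or $\tilde a$ is part of this definition. We denote by $\FF_R$ the set of non-increasing Lipschitz functions $f$ such that $|f|\leq R$ on some interval
\[
[y_0-1/R,\,y_0+1/R]\subset[-R,R].
\]
Both $\CC$ and $\FF_R$ increase with $R$, so that $R$ can always be enlarged. Under Hypothesis \ref{H1}, all the $f_\la$ belong to $\FF_R$ if $R$ is large. If $f\in\FF_R$ and $\ph\in B_R$, comparison with $\pm R(1+t-s)$ gives
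\begin{equation}\label{apriori}
\|\Psi^f_{s,t}\ph\|\leq R(1+t-s)\leq R_1:=R(1+T).
\end{equation}
We set $\KK=K(R_1+3)$ and
\[
\dd(\Phi,\Phi')=\sup\big\{\|\Phi_{s,t}\ph-\Phi'_{s,t}\ph\|\,:\,0\leq s\leq t\leq T,\ \ph\in B_{R_1}\big\}.
\]

Now let $f$ and $\ph$ be smooth, and let $u$ solve \eqref{smooth}. We denote by $\mathcal L_u$ the linearization along $u$ of the equation \emph{without} $f$, namely
\[
\mathcal L_u\psi=\partial_t\psi-\Delta\psi-\tilde a(t,x,u)\cdot\nabla\psi-\big(\partial_ua(t,x,u)+\partial_u\tilde a(t,x,u)\cdot\nabla u\big)\psi .
\]
If $\psi$ is smooth and $\mathcal L_u\psi=0$, by comparing derivatives at $h=0$ we get
\begin{equation}\label{onestep}
u_{\theta+h}=\Phi_{\theta,\theta+h}u_\theta+hf(u_{\theta+h})+O(h^2),\qquad
\psi_{\theta+h}=D\Phi_{\theta,\theta+h}(u_\theta)\psi_\theta+O(h^2).
\end{equation}
The remainders are uniform in $(\theta,x)$, with constants that depend on the particular equation. Summing the increments of $\Phi_{\theta,t}u_\theta$ and of $D\Phi_{\theta,t}(u_\theta)\psi_\theta$ along a partition, and letting $h\to0$, we obtain Alekseev's formulas
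\begin{align}
u_t&=\Phi_{s,t}u_s+\int_s^tD\Phi_{\theta,t}(u_\theta)f(u_\theta)\,d\theta,\label{AG1}\\
\psi_t&=D\Phi_{s,t}(u_s)\psi_s+\int_s^tD^2\Phi_{\theta,t}(u_\theta)[f(u_\theta),\psi_\theta]\,d\theta.\label{AG2}
\end{align}
By approximation, \eqref{AG1} holds for all Lipschitz $f$ and all $\ph\in E$.

The next result contains all the estimates we need from regularity structures.

\begin{Proposition}\label{prop-rs}
Assume Hypotheses \ref{H2} and \ref{H3}, and let $\Phi^\e$ be the flow of \eqref{free}. There are deterministic $\alpha$ and $R$ such that the flows $\Phi^\e$ corresponding to any bounded set of models belong to a single class $\CC(\alpha,R,K)$. On such a set, $\Phi^\e_{s,t}\ph$ is a Lipschitz function of the model, uniformly in $s\leq t$ and in $\ph$ in bounded subsets of $E$.
\end{Proposition}

\begin{proof}
If $b$ and $\sigma$ are supported in $[-R,R]$, then \eqref{free} is of the form \eqref{smooth} with $f=0$. Fix $\gamma$ slightly larger than $-\zeta$, and $h\leq1$. Let $\mathcal D$ be the space $\mathcal D^{\gamma,0}$ of modelled distributions on $(s,s+h]\times\T$, singular at time $s$, with values in the function-like sector \cite[Definition 6.2]{Hai}. The following facts hold uniformly in $s$, $h$ and on bounded sets of models.
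\begin{enumerate}
\item[(a)] The map $\ph\mapsto P_{\cdot-s}\ph$ is bounded from $E$ to $\mathcal D$, because a derivative of parabolic order $n$ of $P_t\ph$ is $O(t^{-n/2}\|\ph\|)$. The reconstruction at a given time, which is the coefficient of $\mathbf 1$, is bounded from $\mathcal D$ to $E$.
\item[(b)] The truncated product is a bounded bilinear map on $\mathcal D$. For smooth $g$, the composition $U\mapsto\hat g(U)$ is Lipschitz on bounded sets \cite[Propositions 6.12 and 6.13]{Hai}, also jointly with the model \cite[Proposition 3.11]{HP}.
\item[(c)] Since $\zeta>-2$, there is $\alpha\in(0,1)$ such that $V\mapsto\mathcal P(\mathbf 1_{t>s}V)$ and $V\mapsto\mathcal P(\mathbf 1_{t>s}V\Xi)$ have norm $O(h^\alpha)$ on $\mathcal D$, with the corresponding Lipschitz bound for two models \cite[Proposition 6.12, Theorem 7.1 and Lemma 7.3]{Hai}.
\end{enumerate}
From (b) and the identity
\[
\hat g(U+V)-\hat g(U)=\int_0^1\widehat{g'}(U+\nu V)\,V\,d\nu
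\]
it follows inductively that $\hat g$ is smooth on $\mathcal D$, with derivatives bounded on bounded sets. Thus \eqref{fix} reads $U=P_{\cdot-s}\ph+\mathcal A(U)$, where $\mathcal A$ and its first three derivatives are $O(h^\alpha)$ on bounded sets.

For $\ph\in B_M$ and $h$ small, the contraction principle and the implicit function theorem give a solution $U(\ph)$ which is bounded together with its first three derivatives. Hence $U(\ph)-P_{\cdot-s}\ph=\mathcal A(U(\ph))$ and its first three derivatives are $O(h^\alpha)$. The reconstruction of $U(\ph)$ solves \eqref{free} and tends to $\ph$ as $t\downarrow s$, so it equals $\Phi^\e_{s,\cdot}\ph$. This proves \eqref{H}. The same contraction gives the Lipschitz dependence on the model for short times. Since large balls are invariant, this extends to $[0,T]$ by composition.
\end{proof}

\section{Main Results}

In what follows, $C$, $c$ and $\tau$ denote positive constants that depend only on $d$, $T$, $\alpha$, $R$ and $K$. We decrease $\tau$ finitely many times, and always assume $\tau\leq1/\KK$ and $\KK\tau^\alpha\leq1/8$.

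Our first result is deterministic.

\begin{Theorem}\label{thm-det}
Assume Hypothesis \ref{H1}, and take $R$ such that $f_\la\in\FF_R$ for all $\la$. Let $\Phi^n\in\CC$ converge to $\Phi\in\overline\CC$, and let $\Psi^{n,\la}$ be the flow obtained by adding $f_\la$ to the equation of $\Phi^n$. Then the limit
\[
\Psi_{s,t}\ph=\lim_{n\to\infty,\ \la\to0}\Psi^{n,\la}_{s,t}\ph
\]
exists, jointly and in either order, uniformly in $s\leq t$ and $\ph\in E_\beta\cap B_R$. It depends only on $\Phi$ and $\beta$, and defines a continuous, order-preserving flow on $E_\beta$. The measures $f_\la(\Psi^{n,\la}_{0,t}\ph)\,dt\,dx$ converge weakly to a finite signed measure $\eta$, which depends only on $\Phi$, $\beta$ and $\ph$.

Moreover, if $\Psi'$ corresponds to $\Phi'\in\overline\CC$ and $\dd=\dd(\Phi,\Phi')$, then for $\ph,\ph'\in E_\beta\cap B_R$
\begin{equation}\label{stab}
\|\Psi_{s,t}\ph-\Psi'_{s,t}\ph'\|\leq C\big(\|\ph-\ph'\|+\dd^{\alpha^2/8}+\omega_R(\dd^{\alpha/8})\big).
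\end{equation}
\end{Theorem}

Next, we consider the renormalized approximations of \eqref{main-eq},
\begin{equation}\label{approx}
\partial_tu_\e\in\Delta u_\e+b(u_\e)+\sigma(u_\e)\,\xi_\e-c_\e(u_\e)-\tilde c_\e(u_\e)\cdot\nabla u_\e-\beta(u_\e),\qquad u_\e(0)=\ph .
\end{equation}
As usual for parabolic variational inequalities \cite{Bre}, the solution $u_\e$ and its reaction term $\eta_\e$ are obtained by replacing $-\beta$ with $f_\la$ and letting $\la\to0$.

\begin{Theorem}\label{thm-stoch}
Under Hypotheses \ref{H1}, \ref{H2} and \ref{H3}, the model $\ZZ$ determines almost surely a rough flow $\Phi$. Let $\Psi$ and $\eta$ be given by Theorem \ref{thm-det}. Then, in probability, $u_\e$ converges to $u=\Psi_{0,\cdot}\ph$, uniformly on $[0,T]\times\T$ and for $\ph$ in bounded subsets of $E_\beta$, and for every $\ph$ the measures $\eta_\e$ converge weakly to $\eta$.
\end{Theorem}

By \eqref{stab} and Proposition \ref{prop-rs}, $u$ is locally Lipschitz in $\ph$ and continuous in $\ZZ$. For one or two walls it is locally H\"older continuous in $\ZZ$.

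\begin{Remark}\label{rem-loc}
Suppose that $b$ and $\sigma$ are merely smooth. The penalized solutions corresponding to two truncations of $(b,\sigma)$ coincide until they leave an open interval on which the truncations agree, and hence so do their uniform limits. Therefore $u_\e$ and $u$ are well defined up to an explosion time. If $D(\beta)$ is bounded there is no explosion, and Theorem \ref{thm-stoch} holds for all smooth $b$ and $\sigma$.
\end{Remark}

In the case of reflection, the solution can be described without reference to the penalization.

\begin{Definition}\label{def-skor}
A continuous function $u:[0,T]\times\T\to[0,\infty)$ solves the \emph{Skorokhod problem} for the rough flow $\Phi$ if
\begin{enumerate}
\item[1.] $u_t\geq\Phi_{s,t}u_s$ for all $s\leq t$;
\item[2.] for every $\delta>0$, as $h\to0$,
\[
\sup\big\{(u_t-\Phi_{s,t}u_s)(x)\,:\,0\leq t-s\leq h,\ u_t(x)\geq\delta\big\}=o(h).
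\]
\end{enumerate}
\end{Definition}

The first condition says that the wall pushes upwards, and the second that it does not act where $u>0$.

\begin{Theorem}\label{thm-skor}
For every rough flow $\Phi$ and every non-negative $\ph\in E$, the Skorokhod problem has a unique solution with $u_0=\ph$. It is the function $\Psi_{0,\cdot}\ph$ of Theorem \ref{thm-det}, with $f_\la(y)=y^-/\la$. The measure $\eta$ is non-negative and $\int u\,d\eta=0$.
\end{Theorem}

Finally, we have the following Wong--Zakai theorem.

\begin{Theorem}\label{thm-wz}
Let $\xi$ be space-time white noise with $d=1$, and let $\xi_\e$ and $c_\e$ be as in Remark \ref{rem-ex}-1. Let $b$ and $\sigma$ be smooth with bounded first derivatives, and let $\beta$ be the reflection at zero. Then, for every non-negative $\ph\in E$, the solution $u_\e$ of \eqref{approx} exists on $[0,T]$ with probability tending to one, and $(u_\e,\eta_\e)$ converges in probability to the It\^o solution $(u,\eta)$ of \eqref{refl}. The convergence is uniform for $u_\e$ and weak for $\eta_\e$.

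Moreover, the It\^o solution has a version such that, almost surely, $\ph\mapsto u$ is Lipschitz in the sup-norm on bounded sets.
\end{Theorem}

\section{The linearized flow}

In this section we fix $\Phi\in\CC$ and turn the sup-norm bounds \eqref{H} into kernel estimates. We first show that $D\Phi$ is local on the parabolic scale.

\begin{Lemma}\label{lem-loc}
Let $\ph\in B_{R_1+1}$ and $0<t-s=r^2\leq\tau$. If $\ell\geq0$ and $k\in E$ vanishes on $B(x,\ell r)$, then
\[
|D\Phi_{s,t}(\ph)k(x)|\leq Ce^{-c\ell}\|k\| .
\]
\end{Lemma}

\begin{proof}
By continuity we can assume that $\ph$ is smooth. Then $G_\theta=D\Phi_{s,\theta}(\ph)$ is the solution operator of a linear parabolic equation with smooth coefficients, and $\|G_\theta-P_{\theta-s}\|\leq1/8$ for $\theta\in[s,t]$.

Choose $A=A(d)$ such that, at all times up to $r^2$, the heat kernel has mass at most $1/8$ outside the ball of radius $Ar/3$. Given $z\in\T$, take $\chi\in E$ with $0\leq\chi\leq1$, equal to $0$ on $B(z,Ar/3)$ and to $1$ outside $B(z,2Ar/3)$. For all $\theta\in[s,t]$ we have
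\[
G_\theta\chi\geq0,\qquad G_\theta\chi(z)\leq\tfrac14,\qquad G_\theta\chi\geq\tfrac34\quad\text{outside }B(z,Ar).
\]
Suppose that $k$ vanishes on $B(z,Ar)$, and let $m$ be the maximum of $|G_\theta k|$ on the cylinder $[s,t]\times\overline{B(z,Ar)}$. Then $|G_\theta k|\leq\frac43m\,G_\theta\chi$ on the parabolic boundary of the cylinder, and hence inside it by the maximum principle. In particular, $|G_\theta k(z)|\leq m/3$.

Now let $m_n$ be the supremum of $|G_\theta k(z)|$ over $\theta\in[s,t]$ and over all $z$ such that $k$ vanishes on $B(z,nAr)$. We have shown that $m_n\leq m_{n-1}/3$. Since $m_0\leq2\|k\|$, the lemma follows.
\end{proof}

For $r>0$ we define
\[
q_r(x)=r^{-d}(1+|x|/r)^{-d-3},\quad x\in\R^d,\qquad\qquad Q_rk=q_r*k,
\]
where $k\in E$ is regarded as a periodic function. For $k\geq0$ we have
\begin{equation}\label{Q1}
Q_rk(z)\leq(1+|x-z|/r)^{d+3}\,Q_rk(x).
\end{equation}
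Moreover, as operators on non-negative functions, for $0<\rho\leq r$,
\begin{equation}\label{Q2}
P_{r^2}\leq CQ_r,\qquad Q_rQ_\rho\leq CQ_r,\qquad Q_rP_{\rho^2}\geq cQ_r,\qquad Q_\rho\leq(r/\rho)^dQ_r .
\end{equation}
For the second inequality, the bound $q_r*q_\rho(x)\leq Cq_r(x)$ is clear if $|x|\leq2r$. Otherwise we use $q_r(x-z)\leq Cq_r(x)$ for $|z|\leq|x|/2$, and $q_\rho(z)\leq Cq_r(x)$ for $|z|>|x|/2$. The third inequality follows from \eqref{Q1}, and the other two are immediate.

\begin{Proposition}\label{prop-ker}
For $\ph\in B_{R_1}$, $0<t-s=r^2\leq\tau$ and $k,\psi\in E$, we have pointwise
\begin{align}
|D\Phi_{s,t}(\ph)k-P_{t-s}k|&\leq Cr^\alpha\,Q_r|k|,\label{ker1}\\
|D^2\Phi_{s,t}(\ph)[k,\psi]|&\leq Cr^\alpha\,\|\psi\|\,Q_r|k|.\label{ker2}
\end{align}
\end{Proposition}

\begin{proof}
We can assume that $\ph$ is smooth and $\|\psi\|\leq1$.

\emph{Step 1.} Let $L$ be either $D\Phi_{s,t}(\ph)-P_{t-s}$ or $D^2\Phi_{s,t}(\ph)[\,\cdot\,,\psi]$. We claim that, for $g\geq0$ and $r/2\leq\rho\leq r$,
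\begin{equation}\label{weighted}
|k|\leq Q_\rho g\quad\Longrightarrow\quad|Lk|\leq Cr^\alpha Q_\rho g .
\end{equation}

Suppose first that $\|k\|\leq1$ and that $k$ vanishes on $B(x,\ell r)$. For the first operator, Lemma \ref{lem-loc} gives $|Lk(x)|\leq Ce^{-c\ell}$. For the second we use Landau's interpolation argument. The function $p(\nu)=D\Phi_{s,t}(\ph+\nu\psi)k(x)$ satisfies $|p|\leq Ce^{-c\ell}$ on $[0,1]$ by Lemma \ref{lem-loc}, and $|p''|\leq1$ by \eqref{H}. Hence
\[
|Lk(x)|=|p'(0)|\leq Ce^{-c\ell}/\nu+\nu,\qquad\nu\in(0,1],
\]
and the choice $\nu=e^{-c\ell/2}$ gives again an exponential bound.

In both cases we also have $\|L\|\leq\KK r^{2\alpha}$. Let $\mu_x$ be the signed measure representing $k\mapsto Lk(x)$. Taking the geometric mean of the two bounds, we get
\[
|\mu_x|(\T)\leq Cr^\alpha,\qquad|\mu_x|\big(\{z:|z-x|>\ell r\}\big)\leq Cr^\alpha e^{-c\ell}.
\]
Integrating \eqref{Q1}, with $\rho$ in place of $r$, against $|\mu_x|$, we obtain \eqref{weighted}.

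\emph{Step 2.} Set $G_{\theta,\theta'}=D\Phi_{\theta,\theta'}(\Phi_{s,\theta}\ph)$. These operators are positive. Let $\Lambda$ be the smallest constant such that $G_{s,s+\rho^2}\leq\Lambda Q_\rho$ on non-negative functions, for all $0<\rho^2\leq\tau\wedge(T-s)$. It is finite, by the Gaussian upper bound for parabolic equations with smooth coefficients.

Let $r_j=2^{-j}r$ and $t_j=s+r_j^2$. Telescoping $P_{t-t_j}G_{s,t_j}k$, we have
\[
G_{s,t}k-P_{t-s}k=\sum_{j\geq0}P_{t-t_j}\big(G_{t_{j+1},t_j}-P_{t_j-t_{j+1}}\big)G_{s,t_{j+1}}k .
\]
Here $|G_{s,t_{j+1}}k|\leq\Lambda Q_{r_{j+1}}|k|$ and $t_j-t_{j+1}=3r_{j+1}^2$, so that \eqref{weighted} applies on $[t_{j+1},t_j]$ with $\rho=r_{j+1}$. Moreover, $t-t_j$ is either $0$, when $j=0$, or belongs to $[3r^2/4,r^2]$. Thus \eqref{Q2} gives $P_{t-t_j}Q_{r_{j+1}}\leq CQ_r$, and
\[
|G_{s,t}k-P_{t-s}k|\leq C\Lambda\sum_{j\geq0}r_j^\alpha\,Q_r|k|\leq C\Lambda r^\alpha Q_r|k| .
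\]
As this holds for every admissible $r$, we get $\Lambda\leq C+C\Lambda\tau^{\alpha/2}$. For $\tau$ small this implies $\Lambda\leq2C$, and \eqref{ker1} follows.

\emph{Step 3.} By the chain rule,
\[
D^2\Phi_{s,t}(\ph)[k,\psi]=\sum_{j\geq0}G_{t_j,t}\,D^2\Phi_{t_{j+1},t_j}(\Phi_{s,t_{j+1}}\ph)\big[G_{s,t_{j+1}}k,\,G_{s,t_{j+1}}\psi\big].
\]
Indeed, the remainder after $n$ terms is $G_{t_n,t}D^2\Phi_{s,t_n}(\ph)[k,\psi]$, which tends to zero by \eqref{H}. We have $\|G_{s,t_{j+1}}\psi\|\leq2$, and Step 2 gives $|G_{s,t_{j+1}}k|\leq CQ_{r_{j+1}}|k|$ and $G_{t_j,t}Q_{r_{j+1}}\leq CQ_r$. By \eqref{weighted}, the $j$-th term is bounded by $Cr_j^\alpha Q_r|k|$. Summing over $j$ we get \eqref{ker2}.
\end{proof}

We record a consequence of \eqref{ker1} and \eqref{Q2}. If $\ph\in B_{R_1}$, $k\geq0$ and $0\leq t-s\leq r^2\leq\tau$, then $Q_rD\Phi_{s,t}(\ph)k\geq(c-C\tau^{\alpha/2})Q_rk$. After decreasing $\tau$ and $c$, we have
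\begin{equation}\label{lower}
Q_r\,D\Phi_{s,t}(\ph)k\geq c\,Q_rk .
\end{equation}

\section{The solution map}

In this section we prove the analogue of the estimate for \eqref{salins} used in \cite{Sal,CGT}. It says that perturbing the argument of the reaction term by at most $\delta$ moves the solution by at most $C\delta$, however steep the reaction term is.

\begin{Theorem}\label{thm-lip}
Let $\Phi\in\CC$, $f\in\FF_R$, $\ph,\ph'\in B_R$ and $0\leq\delta\leq1/(2R)$. Let $g$ be Lipschitz, and assume that $u'=\Psi^g_{s,\cdot}\ph'$ satisfies
\begin{equation}\label{sandwich}
f(u'+\delta)\leq g(u')\leq f(u'-\delta)\qquad\text{on }[s,T]\times\T .
\end{equation}
Then
\[
\sup_{t\in[s,T]}\|u'_t-\Psi^f_{s,t}\ph\|\leq C\big(\|\ph-\ph'\|+\delta\big).
\]
\end{Theorem}

The proof requires two lemmas. In both, $u$ is a solution of \eqref{smooth} with $f\in\FF_R$, started in $B_R$ at some time not later than $s$.

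\begin{Lemma}\label{lem-mass}
If $0\leq t-s\leq r^2\leq\tau$, then
\[
\int_s^tQ_r|f(u_\theta)|\,d\theta\leq C\qquad\text{on }\T .
\]
In particular, the integral of $|f(u)|$ over space and time is at most $C$.
\end{Lemma}

\begin{proof}
After enlarging $R$, we can assume by approximation that $f$ and $u$ are smooth. Let $y_0$ be as in the definition of $\FF_R$, and set
\[
v_\theta=\Phi_{s,\theta}\,y_0,\qquad w=u\vee v,\qquad k=(-f(u)-R)^+ .
\]
By \eqref{H} we have $|v-y_0|\leq1/R$ on $[s,t]$, if $\tau$ is small. We claim that
\begin{equation}\label{kato}
w_{\theta+h}+h\,(k_{\theta+h}-R)\leq\Phi_{\theta,\theta+h}w_\theta+O(h^2).
\end{equation}
Where $u_{\theta+h}\geq v_{\theta+h}$, we have $f(u_{\theta+h})\leq R$, and hence $f(u_{\theta+h})\leq R-k_{\theta+h}$. Then \eqref{kato} follows from \eqref{onestep} and $u_\theta\leq w_\theta$. At the other points $f(u_{\theta+h})\geq-R$, so that $k_{\theta+h}=0$, while $w_{\theta+h}=v_{\theta+h}\leq\Phi_{\theta,\theta+h}w_\theta$. This proves the claim.

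We apply to \eqref{kato} the smooth and order-preserving map $\Phi_{\theta+h,t}$, and get
\[
h\,D\Phi_{\theta+h,t}(w_{\theta+h})k_{\theta+h}\leq\Phi_{\theta,t}w_\theta-\Phi_{\theta+h,t}w_{\theta+h}+2Rh+O(h^2).
\]
Next we apply $Q_r$, use \eqref{lower}, and sum along a uniform partition of $[s,t]$. The right-hand side telescopes and $w$ takes values in $B_{R_1}$. Letting $h\to0$, we obtain
\[
c\int_s^tQ_rk_\theta\,d\theta\leq C\,(2R_1+2R\tau).
\]
The same argument with $u\wedge v$ bounds $(f(u)-R)^+$. Since $|f(u)|\leq R+k+(f(u)-R)^+$, the first assertion follows. For the second, we integrate over $\T$ and cover $[0,T]$ by intervals of length $\tau$.
\end{proof}

\begin{Lemma}\label{lem-psi}
Assume that $f$ and $u$ are smooth, and let $\psi$ solve $\mathcal L_u\psi=0$ with $\psi_s=1$. Then $1/2\leq\psi_t\leq2$ for $0\leq t-s\leq\tau$.
\end{Lemma}

\begin{proof}
Let $t-s=r^2$ and $r_j=2^{-j}r$. If $t-\theta\in[r_{j+1}^2,r_j^2]$, then $Q_{\sqrt{t-\theta}}\leq CQ_{r_j}$. Hence \eqref{AG2}, \eqref{H}, \eqref{ker2} and Lemma \ref{lem-mass} give
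\begin{align*}
|\psi_t-1|&\leq\KK\tau^\alpha+C\sup_{\theta\in[s,t]}\|\psi_\theta\|\,\sum_{j\geq0}r_j^\alpha\int_{t-r_j^2}^tQ_{r_j}|f(u_\theta)|\,d\theta\\
&\leq\frac18+C\tau^{\alpha/2}\sup_{\theta\in[s,t]}\|\psi_\theta\| .
\end{align*}
We take $\tau$ such that $C\tau^{\alpha/2}\leq1/8$. Then the supremum of $\|\psi_t\|$ over $t-s\leq\tau$ is at most $9/7$, and $|\psi_t-1|\leq1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-lip}}

By \eqref{sandwich} and the comparison principle, $u'$ lies between the solutions started from $\ph'$ with reaction terms $f(\cdot+\delta)$ and $f(\cdot-\delta)$. Thus it is enough to consider $g=f(\cdot+z)$, where $z=\pm\delta$. By approximation we can assume that $f$, $\ph$ and $\ph'$ are smooth. For a sufficiently fine mollification, all the functions $f(\cdot+\nu z)$, $\nu\in[0,1]$, belong to $\FF_{4R}$, and we use Lemma \ref{lem-psi} with $4R$ in place of $R$.

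Let $u^\nu$ be the solution with reaction term $f(\cdot+\nu z)$ and initial condition $\ph+\nu(\ph'-\ph)$. Then $w=\partial_\nu u^\nu$ satisfies
\[
\mathcal L_{u^\nu}w+m\,(w+z)=0,\qquad w_s=\ph'-\ph,\qquad m:=-f'(u^\nu+\nu z)\geq0 .
\]
Let $\psi$ be given by Lemma \ref{lem-psi} for $u^\nu$, and let $M=2\max(\|w_s\|,\delta)$. On $[s,s+\tau]$ we have $M\psi\geq\delta$, and therefore
\[
\mathcal L_{u^\nu}(M\psi)+m\,(M\psi+z)\geq0,\qquad\mathcal L_{u^\nu}(-M\psi)+m\,(-M\psi+z)\leq0 .
\]
By the maximum principle, $|w|\leq M\psi\leq4\max(\|w_s\|,\delta)$ on this interval. Repeating the argument on consecutive intervals of length $\tau$, we get
\[
\|w\|\leq4^{\lceil T/\tau\rceil}\max(\|\ph-\ph'\|,\delta).
\]
We conclude by integrating over $\nu\in[0,1]$.\qed

\section{Proof of Theorems \ref{thm-det} and \ref{thm-stoch}}

We estimate separately the effect of the penalization, the effect of a change of flow, and the reaction term.

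\begin{Lemma}\label{lem-pen}
Let $\Phi\in\CC$ and $\la\leq c$. Assume that $\ph\in B_R$ takes values in $D(\beta)$ and that $|\beta^0(\ph)|\leq\la^{-1/2}$. Then $u=\Psi^{f_\la}_{s,\cdot}\ph$ satisfies
\[
|u-J_\la u|=\la|f_\la(u)|\leq C\la^{\alpha/2}.
\]
\end{Lemma}

\begin{proof}
We bound $f_\la(u)$ from below; the other bound is symmetric. Set
\[
m=\la^{-1/2},\qquad\delta=4\KK m^{-\alpha},\qquad h=\delta/m .
\]
For $\la$ small we have $\delta\leq1$, $h\leq\tau$ and $\KK h^\alpha\leq\delta/4$. If $f_\la\geq-m$ on $[-R_1,R_1]$, there is nothing to prove. Otherwise, since $f_\la(\ph)\geq-m$, there is a largest $y_*$ with $f_\la(y_*)=-m$, and $\ph\leq y_*\leq R_1$.

Let $v$ solve \eqref{smooth} on $[\theta,\theta+h]$ with the constant reaction term $-m$ and $v_\theta=y_*+2\delta$. By comparison, $v$ stays in $B_{R_1+3}$. Then \eqref{AG1} and \eqref{H} give
\[
\big|v_t-\big(y_*+2\delta-m(t-\theta)\big)\big|\leq\KK h^\alpha(1+mh)\leq\delta/2 .
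\]
Hence $y_*\leq v\leq y_*+3\delta$ and $v_{\theta+h}\leq y_*+2\delta$. In particular $f_\la(v)\leq-m$, so that $v$ is a supersolution of the equation for $u$. By induction over intervals of length $h$ we get $u\leq y_*+3\delta$. Since $f_\la$ is non-increasing and $1/\la$-Lipschitz,
\[
-\la f_\la(u)\leq\la m+3\delta\leq C\la^{\alpha/2}.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem-flow}
Let $\Phi,\Phi'\in\CC$, and let $f\in\FF_R$ be $1/\la$-Lipschitz, with $\la\leq1$. Let $\Psi^f$ and $\Psi'^f$ be the corresponding flows. Then, for $\ph\in B_R$ and $0<h\leq\tau\wedge(\la/2)$,
\[
\|\Psi^f_{s,t}\ph-\Psi'^f_{s,t}\ph\|\leq C\big(\dd(\Phi,\Phi')/h+h^\alpha/\la\big).
\]
\end{Lemma}

\begin{proof}
We split $[s,t]$ into at most $C/h$ intervals $[t_i,t_{i+1}]$ of length at most $h$, and set $\chi_i=\Psi'^f_{s,t_i}\ph$. The solutions started from $\chi_i$ at time $t_i$ obey \eqref{apriori}, and $|f|\leq C/\la$ on $[-R_1,R_1]$. By \eqref{AG1} and \eqref{H}, for $\theta\in[t_i,t_{i+1}]$,
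\[
\Big\|\Psi^f_{t_i,\theta}\chi_i-\Phi_{t_i,\theta}\chi_i-\int_{t_i}^\theta P_{\theta-\theta'}f(\Psi^f_{t_i,\theta'}\chi_i)\,d\theta'\Big\|\leq Ch^{1+\alpha}/\la,
\]
and the same holds for $\Phi'$. Hence the supremum $e_i$ of $\|\Psi^f_{t_i,\theta}\chi_i-\Psi'^f_{t_i,\theta}\chi_i\|$ over this interval satisfies
\[
e_i\leq\dd(\Phi,\Phi')+e_i/2+Ch^{1+\alpha}/\la .
\]
Now,
\[
\Psi^f_{s,t}\ph-\Psi'^f_{s,t}\ph=\sum_i\Big(\Psi^f_{t_{i+1},t}\Psi^f_{t_i,t_{i+1}}\chi_i-\Psi^f_{t_{i+1},t}\Psi'^f_{t_i,t_{i+1}}\chi_i\Big).
\]
By Theorem \ref{thm-lip}, with $\delta=0$ and $R_1$ in place of $R$, the $i$-th term has norm at most $Ce_i$, and the lemma follows.
\end{proof}

\begin{Lemma}\label{lem-eta}
Let $\Phi\in\CC$, $f\in\FF_R$, $\ph\in B_R$ and $u=\Psi^f_{0,\cdot}\ph$. Let $(t_i)$ be a partition of $[0,T]$ with mesh $h\leq\tau$. Then, for $\chi\in C^1([0,T]\times\T)$,
\[
\Big|\int_0^T\!\!\int_\T\chi f(u)\,dx\,dt-\sum_i\int_\T\chi_{t_{i+1}}\big(u_{t_{i+1}}-\Phi_{t_i,t_{i+1}}u_{t_i}\big)\,dx\Big|\leq C\|\chi\|_{C^1}h^{\alpha/2}.
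\]
\end{Lemma}

\begin{proof}
We insert \eqref{AG1} in the sum. By \eqref{ker1}, replacing $D\Phi_{\theta,t_{i+1}}(u_\theta)$ with $P_{t_{i+1}-\theta}$ produces a total error of at most $Ch^{\alpha/2}\|\chi\|\iint|f(u)|$. The heat semigroup is symmetric, and $\|P_{t_{i+1}-\theta}\chi_{t_{i+1}}-\chi_\theta\|\leq C\|\chi\|_{C^1}h^{1/2}$. We conclude by Lemma \ref{lem-mass}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-det}}

\emph{Step 1.} We show that, for every flow in $\CC$, every $\ph\in E_\beta\cap B_R$ and all small $0<\mu<\la$,
\begin{equation}\label{cauchy}
\|\Psi^{f_\la}_{s,t}\ph-\Psi^{f_\mu}_{s,t}\ph\|\leq C\big(\la^{\alpha/2}+\omega_R(\sqrt\la)\big).
\end{equation}
Take $\la$ so small that $\omega_R(\sqrt\la)\leq1$, and set $\bar\ph=J_{\sqrt\la}\,\ph\in B_{R+1}$. Then
\[
\|\bar\ph-\ph\|\leq\omega_R(\sqrt\la),\qquad|\beta^0(\bar\ph)|\leq|f_{\sqrt\la}(\ph)|\leq\la^{-1/2}.
\]
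By Lemma \ref{lem-pen}, with $R+1$ in place of $R$, the function $u=\Psi^{f_\la}_{s,\cdot}\bar\ph$ satisfies $\la|f_\la(u)|\leq\delta:=C\la^{\alpha/2}$. The definition of $J_\la$ gives the identity
\[
f_\la(y)=f_\mu\big(y+(\la-\mu)f_\la(y)\big),
\]
so that $f_\mu(u+\delta)\leq f_\la(u)\leq f_\mu(u-\delta)$. By Theorem \ref{thm-lip}, $u$ is within $C(\delta+\|\bar\ph-\ph\|)$ of $\Psi^{f_\mu}_{s,\cdot}\ph$, and within $C\|\bar\ph-\ph\|$ of $\Psi^{f_\la}_{s,\cdot}\ph$. This proves \eqref{cauchy}. Since $J_\la u\in D(\beta)$, it also shows that the values of $\Psi^{f_\la}_{s,t}\ph$ approach $\overline{D(\beta)}$ uniformly as $\la\to0$.

\emph{Step 2.} Let $f\in\FF_R$. By Lemma \ref{lem-flow}, the flows obtained by adding $f$ to the equation of $\Phi^n$ converge uniformly on bounded sets, and the limit depends only on $\Phi$ and $f$. We still denote it by $\Psi^f$. Since \eqref{cauchy} is uniform in $n$, the limit $\Psi$ exists jointly and in either order, and takes values in $E_\beta$. Continuity, preservation of order and the Lipschitz bound in $\ph$ pass to the limit. The flow property does as well, thanks to the Lipschitz bound.

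To prove \eqref{stab} it remains to treat $\ph=\ph'$, and by \eqref{apriori} we can assume that $\dd>0$ is small and $\omega_R(\dd^{\alpha/8})\leq1$. We take $\la=\dd^{\alpha/4}$ and $h=\dd^{1/2}$. Then Lemma \ref{lem-flow} contributes $C\dd^{\alpha/4}$, and \eqref{cauchy} contributes $C(\dd^{\alpha^2/8}+\omega_R(\dd^{\alpha/8}))$.

\emph{Step 3.} By Lemma \ref{lem-mass}, the measures $f_\la(\Psi^{n,\la}_{0,t}\ph)\,dt\,dx$ have uniformly bounded total variation. For a fixed partition, the sum in Lemma \ref{lem-eta} converges to the same expression formed with $\Phi$ and $u=\Psi_{0,\cdot}\ph$. As $h$ is arbitrary, the measures converge weakly, and their limit is determined by $\Phi$ and $u$.\qed

\subsection{Proof of Theorem \ref{thm-stoch}}

Every sequence $\e\to0$ has a subsequence along which $\ZZ_\e\to\ZZ$ almost surely. By Proposition \ref{prop-rs}, along it the flows $\Phi^\e$ belong almost surely to a single random class $\CC$ and converge to a rough flow $\Phi$. For short times $\Phi$ is the reconstruction of the solution of \eqref{fix} for $\ZZ$, so it does not depend on the subsequence. Theorem \ref{thm-det}, with $\la\to0$ taken first, gives the almost sure convergence of $(u_\e,\eta_\e)$ along the subsequence. This implies convergence in probability of the whole family.\qed

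\section{Proof of Theorem \ref{thm-skor}}

Here $f_\la(y)=y^-/\la\geq0$. We write $u=\Psi_{0,\cdot}\ph$ and $u^\la=\Psi^{f_\la}_{0,\cdot}\ph$, and we denote by $u^{n,\la}$ the approximations of Theorem \ref{thm-det}. Since $u^{n,\la}\to u$ uniformly, $f_\la(u^{n,\la})$ eventually vanishes on every compact subset of $\{u>0\}$. Hence $\eta\geq0$ and $\int u\,d\eta=0$.

\emph{Step 1. The function $u$ is a solution.} By comparison $\Psi^{f_\la}\geq\Phi$, which gives condition 1 of Definition \ref{def-skor}. Fix $\delta>0$. By uniform continuity there is $\rho\leq\sqrt\tau$ such that $u_t(x)\geq\delta$ implies $u_\theta\geq\delta/2$ on $B(x,\rho)$ for $0\leq t-\theta\leq\rho^2$. For $n$ large and $\la$ small, $f_\la(u^{n,\la})$ vanishes on these cylinders. Moreover,
\[
q_r(z)\leq C(r/\rho)^3q_\rho(z),\qquad r\leq\rho\leq|z| .
\]
Thus, if $u_t(x)\geq\delta$ and $t-s\leq h\leq\rho^2$, from \eqref{AG1}, \eqref{ker1} and Lemma \ref{lem-mass} we get
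\[
\big(u^{n,\la}_t-\Phi^n_{s,t}u^{n,\la}_s\big)(x)\leq C\,\frac{h^{3/2}}{\rho^3}\int_s^tQ_\rho f_\la(u^{n,\la}_\theta)(x)\,d\theta\leq C\,\frac{h^{3/2}}{\rho^3}.
\]
Passing to the limit, we obtain condition 2.

\emph{Step 2. A comparison principle.} Let $g\in\FF_R$ and let $v:[0,T]\to E$ be bounded. Suppose that
\begin{equation}\label{sub}
v_t\leq\Psi^g_{s,t}v_s+o(h),\qquad\text{uniformly for }0\leq t-s\leq h .
\end{equation}
The flow $\Psi^g$ is order-preserving and, by Theorem \ref{thm-lip}, Lipschitz on bounded sets. Along a uniform partition of $[0,t]$ with mesh $h$, we therefore have
\[
\Psi^g_{t_{i+1},t}v_{t_{i+1}}\leq\Psi^g_{t_i,t}v_{t_i}+o(h).
\]
Summing and letting $h\to0$, we get $v_t\leq\Psi^g_{0,t}v_0$. The same holds with the inequalities reversed.

\emph{Step 3. Uniqueness.} Let $w$ be a solution with $w_0=\ph$, and enlarge $R$ so that $\|w\|\leq R$. If $0\leq\chi\in B_R$ and $0\leq\theta-s\leq h\leq\tau$, then $\Psi^{f_\la}_{s,\theta}\chi\geq\Phi_{s,\theta}\chi\geq-\KK h^\alpha$. So, for smooth flows, \eqref{AG1} gives
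\[
\Psi^{f_\la}_{s,t}\chi\leq\Phi_{s,t}\chi+Ch^{1+\alpha}/\la,\qquad 0\leq t-s\leq h,
\]
and this inequality passes to rough flows. Taking $\chi=w_s$ and using condition 1, we get $w_t\geq\Psi^{f_\la}_{s,t}w_s-o(h)$. By Step 2, $w\geq u^\la$, and hence $w\geq u$.

For the opposite inequality we raise the wall. For $\delta>0$ small, let
\[
g=f_\la(\cdot-2\delta),\qquad\bar u=\Psi^g_{0,\cdot}(\ph+2\delta).
\]
Lemma \ref{lem-pen}, applied to the wall at height $2\delta$, shows that $\bar u\geq\delta$ if $\la$ is small. We claim that $v=w\vee\bar u$ satisfies \eqref{sub}. Where $w_t>\bar u_t$ we have $w_t\geq\delta$, so that by condition 2
\[
v_t=w_t\leq\Phi_{s,t}w_s+o(h)\leq\Psi^g_{s,t}v_s+o(h).
\]
At the other points, $v_t=\Psi^g_{s,t}\bar u_s\leq\Psi^g_{s,t}v_s$. Since $v_0=\bar u_0$, Step 2 gives $w\leq\bar u$. By Theorem \ref{thm-lip}, $\bar u\leq u^\la+C\delta$. Letting first $\la\to0$ and then $\delta\to0$, we conclude that $w\leq u$.\qed

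\section{Proof of Theorem \ref{thm-wz}}

An It\^o solution of \eqref{refl} is an adapted pair $(u,\eta)$, with $u\geq0$ continuous, $\eta\geq0$ and $\int u\,d\eta=0$, such that for all $t\leq T$ and $\chi\in C^2(\T)$
\begin{equation}\label{weak}
\int_\T(u_t-\ph)\chi\,dx=\int_0^t\!\!\int_\T\big(u\chi''+b(u)\chi\big)\,dx\,ds+\int_0^t\!\!\int_\T\sigma(u)\chi\,\xi(ds,dx)+\int_0^t\!\!\int_\T\chi\,d\eta .
\end{equation}
For Lipschitz $b$ and $\sigma$ there is a unique solution, and uniqueness also holds up to stopping times. This is the result of \cite{XZ}. It is stated there for Dirichlet boundary conditions. The proof, which combines the sup-norm estimate of \cite{NP} with moment bounds for the stochastic convolution, is the same on the circle.

\emph{Step 1.} Assume that $b$ and $\sigma$ have compact support. By Theorem \ref{thm-stoch}, we only have to identify the limit $(u,\eta)$.

Fix $\la$, and let $f^\delta$ be a mollification of $f_\la$ with a non-negative kernel supported in $[-\delta,\delta]$. The theorem of Hairer and Pardoux recalled in Remark \ref{rem-ex} applies to the drift $b+f^\delta$. Hence $\Psi^{f^\delta}_{0,\cdot}\ph$ is almost surely the It\^o solution of the equation with this drift and no reflection. We have
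\[
f_\la(\cdot+\delta)\leq f^\delta\leq f_\la(\cdot-\delta),\qquad|f^\delta-f_\la|\leq\delta/\la .
\]
By the first bound and Theorem \ref{thm-lip}, $\Psi^{f^\delta}_{0,\cdot}\ph$ converges to $u^\la=\Psi^{f_\la}_{0,\cdot}\ph$ as $\delta\to0$. By the second, the It\^o solutions converge to the one with drift $b+f_\la$. Therefore $u^\la$ is adapted and satisfies \eqref{weak} with $\eta^\la=f_\la(u^\la)\,dt\,dx$ in place of $\eta$.

Now let $\la\to0$. Almost surely $u^\la\to u$ uniformly and $\eta^\la\to\eta$ weakly, and the $u^\la$ are bounded by a deterministic constant. Thus all the terms of \eqref{weak} but the last converge in probability, uniformly in $t$, and so the last one converges to a continuous process. The choice $\chi=1$ shows that $\eta$ charges no set $\{t\}\times\T$. Hence this process is $\int_0^t\int_\T\chi\,d\eta$, and \eqref{weak} holds. By Theorem \ref{thm-skor} we have $u\geq0$, $\eta\geq0$ and $\int u\,d\eta=0$. So $(u,\eta)$ is the It\^o solution.

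\emph{Step 2.} In the general case, let $b_n$ and $\sigma_n$ be smooth, compactly supported and equal to $b$ and $\sigma$ on $[-n,n]$. Let $u$ be the It\^o solution. On the event $\{\|u\|<n-1\}$, whose probability tends to one as $n\to\infty$, it coincides with the It\^o solution of the truncated equation. By Step 1, the truncated approximations are within distance $1$ of the latter with probability tending to one as $\e\to0$. On the intersection of these two events they coincide with $(u_\e,\eta_\e)$, by Remark \ref{rem-loc}. Letting first $\e\to0$ and then $n\to\infty$, we obtain the convergence.

Finally, let $\Psi^{(n)}$ be the flow of Theorem \ref{thm-stoch} for $(b_n,\sigma_n)$. Almost surely, for every integer $M$ there is $n$ such that $\Psi^{(n)}_{0,t}M<n-1$ on $[0,T]$, because the It\^o solution started from the constant $M$ is bounded. By preservation of order, the same bound holds for all $0\leq\ph\leq M$. By Remark \ref{rem-loc}, for these $\ph$ the function $\Psi^{(n)}_{0,\cdot}\ph$ does not change if $n$ is increased. Its eventual value is a version of the It\^o solution, and by \eqref{stab} it is Lipschitz on $\{0\leq\ph\leq M\}$.\qed

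\end{document}
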